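# Martin's axiom does not imply ω₁² → (ω₁², 3)²

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős and Hajnal asked whether $\mathrm{MA}_{\aleph_1}+2^{\aleph_0}=\aleph_2$ implies $\omega_1^2\to(\omega_1^2,3)^2$. We show that it does not. In the same model $\omega_1\not\to(\omega_1,\omega^2+1)^2$. Consequently $\mathrm{MA}_{\aleph_1}$ implies $\omega_1\to(\omega_1,\alpha)^2$ exactly when $\alpha\le\omega^2$. Both counterexamples survive every ccc forcing, and no large cardinals are used.

## 1. Introduction

The relation $\gamma\to(\alpha,\beta)^2$ says that every graph on the ordinal $\gamma$ has an independent set of order type $\alpha$ or a clique of order type $\beta$. Products and powers in these relations are ordinal operations.

**The relation $\omega_1^2\to(\omega_1^2,3)^2$.** Hajnal [8] refuted this relation under CH. Takahashi [15] weakened the hypothesis to the stick principle, and Larson [10] weakened it to $\mathfrak d=\aleph_1$; see [4]. CH also refutes $\omega_1\cdot\omega\to(\omega_1\cdot\omega,3)^2$, but Baumgartner [3] proved that relation from $\mathrm{MA}_{\aleph_1}$.

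Erdős and Hajnal asked whether $\mathrm{MA}_{\aleph_1}+2^{\aleph_0}=\aleph_2$ implies $\omega_1^2\to(\omega_1^2,3)^2$; see [5]. To my knowledge, the strongest earlier result in this direction is Golshani's [6], which obtains the negative relation together with Martin's axiom for $\sigma$-centered posets.

**The relations $\omega_1\to(\omega_1,\alpha)^2$.** The case $\alpha=\omega+1$ is a theorem of ZFC. The case $\alpha=\omega+2$ fails under CH [7], under $\mathfrak b=\aleph_1$ [18], if there is a Suslin tree [12], and under the stick principle [4]. Each of these hypotheses contradicts $\mathrm{MA}_{\aleph_1}$.

Todorcevic [16] proved the relation for all countable $\alpha$ from PFA. It is known that $\mathrm{MA}_{\aleph_1}$ gives $\alpha=\omega^2$, a result I recall as also due to Todorcevic. To my knowledge it has been open whether $\mathrm{MA}_{\aleph_1}$ gives all countable $\alpha$.

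We answer both questions negatively.

**Theorem A.** Assume $2^{\aleph_1}=\aleph_2$. There is a ccc poset of size $\aleph_2$ adding graphs $G_1$ on $\omega_1^2$ and $G_2$ on $\omega_1$ such that the following hold in the extension and in every further ccc extension.

1. $G_1$ has no triangle and no independent set of type $\omega_1^2$.
2. $G_2$ has no clique of type $\omega^2+1$ and no uncountable independent set.

**Corollary B.** Assume GCH and let $\kappa\ge\aleph_2$ be regular. Some ccc extension satisfies
$$\mathrm{MA},\qquad 2^{\aleph_0}=\kappa,\qquad \omega_1^2\not\to(\omega_1^2,3)^2,\qquad \omega_1\not\to(\omega_1,\omega^2+1)^2 .$$

The ordinal $\omega^2+1$ is optimal. Section 7 includes a proof of the known positive result that shows this. We do not decide whether $\omega_1^2\to(\omega_1^2,3)^2$ is consistent with ZFC.

**Method.** Krueger [9] obtains a forcing axiom while keeping an Aronszajn tree $T^*$ without stationary antichains. His key notion is genericity of a node $x$ over a countable model $N$: every set in $N$ that contains $x$ also contains an earlier node in a prescribed relation to $x$. This reflection property supports a bookkeeping iteration that disposes of each potential counterexample in turn [9, Definition 1.3 and Proposition 2.3].

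We take from Krueger the aim of forcing an axiom while keeping a counterexample, and we phrase our amalgamation property in the style of his genericity, with marked finite graphs in place of nodes. Krueger's axiom must omit some ccc posets, since $T^*$ can be specialized. Our iteration instead makes *every* ccc poset preserve the graph, by planting an uncountable antichain in each poset that would not.

Planting antichains is the "explicit contradiction" method of Abraham, Rubin and Shelah [1]; see [2, 11, 14] for related constructions. The difficulty here is that different stages of the iteration make conflicting demands on one vertex. We let each demand be met by either of two vertices, and we arrange that these pairs form a forest. Each demand can then be given its own vertex.

## 2. Generic marked conditions

A *model* is a countable $N\prec H(\omega_2)$, and $\delta_N=N\cap\omega_1$. Stronger conditions are smaller.

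A *gauge* is an ordinal-valued function $\ell$ with $\operatorname{dom}\ell\subseteq\omega_1$ and $\ell(v)\le v$. A set $X\subseteq\operatorname{dom}\ell$

- is *$\ell$-unbounded* if $\ell[X]$ is unbounded in $\omega_1$;
- is *$\ell$-spread* if $v<\ell(v')$ whenever $v<v'$ are in $X$;
- *lies above* $\varepsilon$ if $\ell(v)\ge\varepsilon$ for all $v\in X$.

A *pattern* is a pair $\tau=(\ell^-,\ell^+)$ of gauges. A graph on $\omega_1$ *realizes* $\tau$ if, for every $\ell^-$-unbounded $X$ and every $\ell^+$-unbounded $Z$, there are adjacent $x\in X$ and $z\in Z$ with $x<z$.

A *graph poset* is a poset $\mathbb H$ whose conditions are finite graphs $p$ with vertex sets $V_p\subseteq\omega_1$, such that:

- the empty graph is the largest condition;
- if $q\le p$, then $p$ is an induced subgraph of $q$;
- for each $v<\omega_1$, the set $\{p:v\in V_p\}$ is dense.

The union of a generic filter is a graph on $\omega_1$, the *generic graph*.

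Let $\vec\tau=\langle(\ell_i^-,\ell_i^+):i\in I\rangle$ be a finite sequence of patterns, with repetitions allowed. A *$\vec\tau$-marked condition* is a tuple $m=(p,\langle X_i,Z_i:i\in I\rangle)$ such that:

- $p\in\mathbb H$;
- the $2|I|$ sets $X_i,Z_i$ are pairwise disjoint subsets of $V_p$;
- $X_i$ is $\ell_i^-$-spread and $Z_i$ is $\ell_i^+$-spread.

We say that $m$ *lies above* $\varepsilon$ if every $X_i$ and $Z_i$ does, each for its own gauge. For another $\vec\tau$-marked condition $m'=(p',\langle X'_i,Z'_i\rangle)$, write $m'\lhd m$ if there is $r\le p',p$ in which every vertex of $X'_i$ is adjacent to every vertex of $Z_i$, for each $i\in I$.

The following is our analogue of Krueger's generic nodes.

**Definition 2.1.** A $\vec\tau$-marked condition $m$ is *$N$-generic* if, whenever $A\in N$ is a set of $\vec\tau$-marked conditions with $m\in A$, there is $m'\in A\cap N$ with $m'\lhd m$.

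Let $\mathcal L$ be a nonempty set of patterns. We say that $\mathbb H$ is *$\mathcal L$-reflecting* if, for every finite sequence $\vec\tau$ from $\mathcal L$ and every model $N$ containing $\mathbb H$ and $\vec\tau$, every $\vec\tau$-marked condition lying above $\delta_N$ is $N$-generic.

**Theorem 2.2.** Assume $2^{\aleph_1}=\aleph_2$, and let $\mathbb H$ be an $\mathcal L$-reflecting graph poset. There is a ccc iteration $\mathbb P$, with first step $\mathbb H$ and a dense subset of size $\aleph_2$, such that the generic graph realizes every $\tau\in\mathcal L$ in $V^{\mathbb P}$ and in every ccc extension of $V^{\mathbb P}$.

### The amalgam

Both applications verify reflection in the same way. Let $N$ be a model containing $\mathbb H$ and $\vec\tau$, and put $\delta=\delta_N$. Let $A\in N$ be a set of $\vec\tau$-marked conditions, and suppose $m=(p,\langle X_i,Z_i\rangle)\in A$ lies above $\delta$.

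Put $R=V_p\cap\delta$ and choose $\varepsilon<\delta$ with $R\subseteq\varepsilon$. Then $m$ is a member of $A$ that lies above $\varepsilon$ and whose graph restricted to $\varepsilon$ is $p{\restriction}R$. By elementarity, some $m'=(p',\langle X'_i,Z'_i\rangle)\in A\cap N$ has the same properties. Thus
$$V_{p'}=R\cup L,\qquad V_p=R\cup U,\qquad R\subseteq\varepsilon,\quad L\subseteq[\varepsilon,\delta),\quad U\subseteq[\delta,\omega_1),$$
with $X'_i\subseteq L$ and $Z_i\subseteq U$.

The *amalgam* is the graph $r$ on $R\cup L\cup U$ whose edges are those of $p'$, those of $p$, and all $\{x,z\}$ with $x\in X'_i$ and $z\in Z_i$ for some $i$. Both $p'$ and $p$ are induced subgraphs of $r$. To prove that $\mathbb H$ is $\mathcal L$-reflecting, it suffices to show that every such amalgam is a condition below $p'$ and $p$.

## 3. Proof of Theorem 2.2

### Chains and forests

Fix a pattern $\tau=(\ell^-,\ell^+)$. A *$\tau$-block* is a quadruple
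$$b=(x_0,x_1,z_0,z_1)\in(\operatorname{dom}\ell^-)^2\times(\operatorname{dom}\ell^+)^2 .$$
Put $b^-=\{x_0,x_1\}$ and $b^+=\{z_0,z_1\}$. The *levels* of the four entries are $\ell^-(x_0)$, $\ell^-(x_1)$, $\ell^+(z_0)$ and $\ell^+(z_1)$.

A *$\tau$-chain* is an $\omega_1$-sequence of $\tau$-blocks with the following property: when the entries are listed block after block, the level of each entry exceeds all earlier entries. Both the entries and their levels are then strictly increasing. We identify a chain with its set of blocks.

Write $\exists^\pm v\,\varphi(v)$ to mean that $\{v\in\operatorname{dom}\ell^\pm:\varphi(v)\}$ is $\ell^\pm$-unbounded. A set $T\subseteq(\omega_1)^4$ is *$\tau$-large* if
$$\exists^-x_0\ \exists^-x_1\ \exists^+z_0\ \exists^+z_1\quad (x_0,x_1,z_0,z_1)\in T .$$
One can then choose a block in $T$ entry by entry, making each level as high as desired. Largeness is absolute between transitive models with the same $\omega_1$.

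Let $\langle B_j:j\in J\rangle$ be a family in which each $B_j$ is empty or is a chain for some pattern. For $I\subseteq J$ and $\varepsilon<\omega_1$, define a multigraph $F(I,\varepsilon)$ on $\omega_1$. It has one edge $b^-$ and one edge $b^+$ for every $j\in I$ and every $b\in B_j$ whose entries are all at least $\varepsilon$. This auxiliary multigraph is unrelated to the generic graph.

Call the family *sparse* if for every finite $I\subseteq J$ there is $\varepsilon<\omega_1$ such that $F(I,\varepsilon)$ is a forest. Parallel edges count as a cycle.

**Lemma 3.1.** Suppose $\langle B_j:j\in J\rangle$ is sparse, $|J|\le\aleph_1$, and $T$ is $\tau$-large. Then there is a $\tau$-chain $B\subseteq T$ whose addition leaves the family sparse.

*Proof.* Write $J$ as an increasing union of countable sets $J_\nu$, for $\nu<\omega_1$. Each chain contributes a matching, so all connected components of $F(J_\nu,0)$ are countable.

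Choose blocks $b_\nu\in T$ recursively, entry by entry. When an entry of $b_\nu$ is to be chosen, the $F(J_\nu,0)$-components of all previously chosen entries have countable union. Choose the entry with level above that union. This produces a $\tau$-chain $B$.

Let $I\subseteq J$ be finite, and choose $\nu$ with $I\subseteq J_\nu$. Choose $\varepsilon$ above all entries of the blocks $b_\mu$ with $\mu<\nu$, and large enough that $F(I,\varepsilon)$ is a forest. The entries of the blocks $b_\mu$ with $\mu\ge\nu$ lie in pairwise distinct components of this forest. Hence each edge that $B$ contributes above $\varepsilon$ joins two distinct components, and no component meets two such edges. Adding these edges creates no cycle. ∎

Given a graph $G$ on $\omega_1$, call a subset $S$ of a chain a *trap* if, whenever $b$ precedes $d$ in $S$, there is an edge of $G$ between $b^-$ and $d^+$.

### The iteration

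We define a finite support iteration $\langle\mathbb P_i,\dot{\mathbb Q}_i:i<\omega_2\rangle$ with limit $\mathbb P=\mathbb P_{\omega_2}$, proving simultaneously that it is ccc. Let $\mathbb Q_0=\mathbb H$, and let $G$ be its generic graph.

At a stage $i\ge1$, bookkeeping supplies a pattern $\tau_i\in\mathcal L$ and a $\mathbb P_i$-name for a set $T_i\subseteq(\omega_1)^4$. Work in $V^{\mathbb P_i}$, where the family $\langle B_j:1\le j<i\rangle$ chosen so far is sparse.

If $T_i$ is $\tau_i$-large, use Lemma 3.1 to choose a $\tau_i$-chain $B_i\subseteq T_i$ that keeps the family sparse. Otherwise put $B_i=\emptyset$. Sparseness persists to ccc extensions and concerns only finite subfamilies, so it also holds at limit stages.

Let $\mathbb Q_i$ consist of the finite partial functions from $B_i$ to $\omega$ all of whose fibers are traps, ordered by reverse inclusion. Any block of $B_i$ can be added to a condition by giving it an unused value. Thus $\mathbb Q_i$ makes $B_i$ a countable union of traps.

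Call $p\in\mathbb P_j$ *determined* if $p(0)\in\mathbb H$ and, for every nonzero $i$ in its support:

- $p(i)$ is the canonical name of a finite function, which we identify with $p(i)$;
- all entries of all blocks in $\operatorname{dom}p(i)$ belong to $V_{p(0)}$.

Determined conditions are dense, by induction on $j$. At a successor step, decide the last coordinate, extend the preceding part to a determined condition, and add the required vertices at coordinate $0$. Limit steps are immediate from finite support.

**Lemma 3.2.** $\mathbb P_j$ is ccc for $1\le j\le\omega_2$.

*Proof.* Assume that $\mathbb P_i$ is ccc for all $i<j$. Let $\langle p_\xi:\xi<\omega_1\rangle$ be determined conditions in $\mathbb P_j$.

*Thinning out.* We may assume that the supports, with $0$ removed, form a $\Delta$-system with root $I$. We may also assume that, for each $i\in I$, the sets $\operatorname{dom}p_\xi(i)$ form a $\Delta$-system and the functions $p_\xi(i)$ agree on its root. Call the blocks of $p_\xi(i)$ outside that root *new*.

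If $I\neq\emptyset$, sparseness and the ccc of $\mathbb P_{\max I}$ give a single $\varepsilon<\omega_1$ such that $F(I,\varepsilon)$ is forced to be a forest. If $I=\emptyset$, put $\varepsilon=0$.

Fix $i\in I$ and $\zeta<\omega_1$. Only countably many blocks of $B_i$ have an entry of level below $\zeta$. Since $\mathbb P_i$ is ccc, some countable set in $V$ is forced to contain all these blocks. For different $\xi$, the sets of new blocks of $p_\xi(i)$ are disjoint. So only countably many $\xi$ have a new block in $p_\xi(i)$ with an entry of level below $\zeta$. After passing to a subsequence and reindexing, we may therefore assume:

> For each $i\in I$, all entries of new blocks of $p_\xi(i)$ have level at least $\max(\xi,\varepsilon)$.

*Choosing representatives.* Fix $\xi$. Consider the finite multigraph with edges $b^-$ and $b^+$, for $i\in I$ and $b$ a new block of $p_\xi(i)$. The condition $p_\xi$ forces it to be contained in $F(I,\varepsilon)$, so it is a forest.

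Root each component of this forest, and assign to each edge its endpoint farther from the root. Distinct edges receive distinct vertices. For $i\in I$, let $X_i^\xi$ be the set of vertices assigned to the edges $b^-$ coming from $p_\xi(i)$. Define $Z_i^\xi$ in the same way from the edges $b^+$.

These $2|I|$ sets are pairwise disjoint. They are spread for the corresponding gauges, because the blocks of $p_\xi(i)$ are forced to belong to one $\tau_i$-chain. Hence
$$m_\xi=\bigl(p_\xi(0),\langle X_i^\xi,Z_i^\xi:i\in I\rangle\bigr)$$
is a $\vec\tau$-marked condition lying above $\xi$, where $\vec\tau=\langle\tau_i:i\in I\rangle$.

*Using genericity.* Take a model $N$ containing $\mathbb H$, $\vec\tau$ and $\langle m_\xi:\xi<\omega_1\rangle$, and put $\delta=\delta_N$. Then $m_\delta$ is $N$-generic. Applying this to $\{m_\xi:\xi<\omega_1\}$ gives $\xi<\delta$ with $m_\xi\lhd m_\delta$. Let $r(0)\le p_\xi(0),p_\delta(0)$ be a witness. For $i\ge1$, put
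$$r(i)=p_\xi(i)\cup p_\delta(i),$$
reading coordinates outside a support as empty.

We check by induction on $i$ that $r{\restriction}i$ is a condition below $p_\xi{\restriction}i$ and $p_\delta{\restriction}i$. Only coordinates $i\in I$ need attention. There $r(i)$ is a function, and $r{\restriction}i$ forces its domain to be contained in $B_i$.

If two blocks in the same fiber both belong to $p_\xi(i)$, or both to $p_\delta(i)$, then the required edge is already forced. Otherwise one is a new block $b$ of $p_\xi(i)$ and the other is a new block $d$ of $p_\delta(i)$. The entries of $b$ are below $\delta$, since $m_\xi\in N$, and those of $d$ are at least $\delta$. So $b$ precedes $d$. The graph $r(0)$ joins the representative of $b^-$ to the representative of $d^+$, as required.

Thus $r$ is a common extension of $p_\xi$ and $p_\delta$. ∎

For $i<\omega_2$, the determined conditions form a dense subset of $\mathbb P_i$ of size at most $\aleph_1$. So there are at most $2^{\aleph_1}=\aleph_2$ nice $\mathbb P_i$-names for subsets of $(\omega_1)^4$. Also $|\mathcal L|\le\aleph_2$. By the ccc, every subset of $(\omega_1)^4$ in $V^{\mathbb P}$ appears at a stage below $\omega_2$.

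The usual bookkeeping therefore ensures that every pair $(\tau,T)$ in the final model, with $\tau\in\mathcal L$ and $T\subseteq(\omega_1)^4$, equals some $(\tau_i,T_i)$. Since largeness is absolute, $V^{\mathbb P}$ satisfies:

$$\text{For every }\tau\in\mathcal L,\text{ every }\tau\text{-large set contains an uncountable trap.}\tag{1}$$

### Every ccc poset preserves the graph

Work in $V^{\mathbb P}$. Let $\mathbb R$ be a ccc poset, possibly trivial, and let $\tau=(\ell^-,\ell^+)\in\mathcal L$. Suppose some $r\in\mathbb R$ forces that $\dot X$ is $\ell^-$-unbounded, that $\dot Z$ is $\ell^+$-unbounded, and that no $x\in\dot X$ is adjacent to a larger $z\in\dot Z$.

Let $T$ be the set of $\tau$-blocks $b$ for which some $r_b\le r$ forces $b^-\subseteq\dot X$ and $b^+\subseteq\dot Z$. Every condition below $r$ has extensions that put vertices of arbitrarily high level into $\dot X$, and likewise into $\dot Z$. Applying this four times shows that $T$ is $\tau$-large.

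By (1), $T$ contains an uncountable trap $S$. If $b$ precedes $d$ in $S$, some $x\in b^-$ is adjacent to some $z\in d^+$, and $x<z$. Hence $r_b$ and $r_d$ are incompatible. This contradicts the ccc of $\mathbb R$ and proves Theorem 2.2. ∎

## 4. A triangle-free graph on ω₁²

Fix $c:\omega_1\to\omega_1$ such that $c(v)\le v$ for all $v$ and every *column* $c^{-1}\{\alpha\}$ is uncountable. Order the vertices lexicographically by $(c(v),v)$. This ordering, denoted $<_c$, has type $\omega_1^2$. The symbol $<$ still denotes the usual order.

Let $\mathbb H_1$ consist of the finite triangle-free graphs on subsets of $\omega_1$ such that

$$x<z\text{ are adjacent}\quad\Longrightarrow\quad c(z)<c(x).\tag{2}$$

This is the nested edge shape of Hajnal's example [8]. Put $q\le p$ if $p$ is an induced subgraph of $q$. Isolated vertices can always be added, so $\mathbb H_1$ is a graph poset.

For $\alpha<\omega_1$, let $\tau_\alpha$ be the pattern given by
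$$\ell^-(x)=c(x)\ \text{ for }c(x)>\alpha,\qquad \ell^+(z)=z\ \text{ for }c(z)=\alpha .$$
Let $\mathcal L_1=\{\tau_\alpha:\alpha<\omega_1\}$.

**Lemma 4.1.** $\mathbb H_1$ is $\mathcal L_1$-reflecting.

*Proof.* Consider an amalgam $r$, with the notation of Section 2. Its added edges satisfy (2), by the definition of the patterns. It remains to exclude triangles.

A triangle cannot lie in $V_{p'}$ or in $V_p$. So it has vertices $x\in L$ and $z\in U$. Since these are adjacent, $x\in X'_i$ and $z\in Z_i$ for some $i$. Let $y$ be the third vertex.

- Suppose $y\in R$. Then $c(y)\le y<\varepsilon\le c(x)\le x$. By (2), $y$ and $x$ are not adjacent.
- Suppose $y\in L$. Since $y$ is adjacent to $z$ and the sets $Z_j$ are disjoint, $y\in X'_i$. But $X'_i$ is independent: if $u<v$ belong to it, then $c(u)\le u<c(v)$, so (2) forbids an edge.
- Suppose $y\in U$. Since $y$ is adjacent to $x$ and the sets $X'_j$ are disjoint, $y\in Z_i$. Then $c(y)=c(z)$, so $y$ and $z$ are not adjacent.

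Each case is contradictory. Thus $r\in\mathbb H_1$ and $r\le p',p$. ∎

**Lemma 4.2.** A graph realizing every pattern in $\mathcal L_1$ has no independent set of $<_c$-type $\omega_1^2$.

*Proof.* Let $Y$ have $<_c$-type $\omega_1^2$. It meets uncountably many columns, since otherwise it would lie in a proper initial segment. It also meets some column $c^{-1}\{\alpha\}$ in an uncountable set $Z$, since otherwise its type would be at most $\omega_1$. Apply $\tau_\alpha$ to $Z$ and $X=\{x\in Y:c(x)>\alpha\}$ to obtain an edge in $Y$. ∎

## 5. A graph with no clique of type ω² + 1

Fix distinct reals $e_\alpha\in2^\omega$ for $\alpha<\omega_1$. For $\alpha\ne\beta$, let $\Delta(\alpha,\beta)$ be the least $n$ with $e_\alpha(n)\ne e_\beta(n)$.

We use Todorcevic's walks [17]. Put $C_{\gamma+1}=\{\gamma\}$. For a nonzero limit $\gamma<\omega_1$, let $C_\gamma$ be cofinal in $\gamma$ of type $\omega$. For $\alpha\le\beta$, define $w_0(\alpha,\beta)=\beta$ and
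$$w_{k+1}(\alpha,\beta)=\begin{cases}\min\bigl(C_{w_k(\alpha,\beta)}\setminus\alpha\bigr)&\text{if }w_k(\alpha,\beta)>\alpha,\\ \alpha&\text{otherwise.}\end{cases}$$
This sequence decreases strictly until it reaches $\alpha$. An immediate induction on $j$ gives

$$a\le\alpha\le w_k(a,\beta)\quad\Longrightarrow\quad w_j(\alpha,\beta)=w_j(a,\beta)\ \text{ for all }j\le k.\tag{3}$$

**Lemma 5.1.** For every uncountable $Z\subseteq\omega_1$ and every $k<\omega$, there is $\lambda<\omega_1$ such that $\{w_k(\lambda,z):z\in Z\setminus\lambda\}$ is uncountable.

*Proof.* The case $k=0$ is trivial. Suppose $\lambda$ works for $k$. For each countable limit $\delta>\lambda$, choose $z_\delta\in Z$ with $\gamma_\delta=w_k(\lambda,z_\delta)>\delta$. The set $C_{\gamma_\delta}\cap\delta$ is finite. By pressing down, there are $\lambda'\ge\lambda$ and uncountably many $\delta>\lambda'$ with $C_{\gamma_\delta}\cap\delta\subseteq\lambda'$. For these $\delta$, (3) gives $w_k(\lambda',z_\delta)=\gamma_\delta$, and therefore $w_{k+1}(\lambda',z_\delta)\ge\delta$. ∎

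Call a triple $a<\alpha<\beta$ *good* if, for $k=\Delta(a,\beta)$,
$$k<\Delta(\alpha,\beta)\qquad\text{and}\qquad\alpha\le w_k(a,\beta).$$

**Lemma 5.2.** Let $G$ be a graph on $\omega_1$ with the following property:

> $(\ast)$ For all $\alpha<\beta$, the triple $(a,\alpha,\beta)$ is good for all but finitely many common neighbors $a<\alpha$ of $\alpha$ and $\beta$.

Then $G$ has no clique of type $\omega^2+1$.

*Proof.* Suppose $A_0<A_1<\cdots<\{\beta\}$ together form a clique, where each $A_n$ has type $\omega$. Applying $(\ast)$ to $\min A_{n+1}$ and $\beta$ shows that $\Delta(\cdot,\beta)$ is bounded on $A_n$. Shrink each $A_n$ to an infinite set on which this function has a constant value $k_n$. By $(\ast)$ again, $k_n<k_{n+1}$.

For each $\alpha\in A_{n+1}$, all but finitely many $a\in A_n$ satisfy $\alpha\le w_{k_n}(a,\beta)$. By (3), these $a$ satisfy
$$\langle w_j(a,\beta):j\le k_n\rangle=\langle w_j(\alpha,\beta):j\le k_n\rangle .$$
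So there is a single sequence $\sigma_n$ that equals the left side for all but finitely many $a\in A_n$, and equals the right side for every $\alpha\in A_{n+1}$. It is strictly decreasing, because $w_{k_n}(a,\beta)\ge\alpha>a$.

For sufficiently large $\alpha\in A_{n+1}$, both $\sigma_n$ and $\sigma_{n+1}$ are initial segments of the walk from $\beta$ to $\alpha$. Hence $\sigma_{n+1}$ properly extends $\sigma_n$. The union of the $\sigma_n$ is an infinite decreasing sequence of ordinals, a contradiction. ∎

Let $\mathbb H_2$ consist of all finite graphs on subsets of $\omega_1$. Put $q\le p$ if $p$ is an induced subgraph of $q$ and the following holds:

> Whenever $\alpha<\beta$ are in $V_p$, and $a\in V_q\setminus V_p$ is a common neighbor of them in $q$ with $a<\alpha$, the triple $(a,\alpha,\beta)$ is good.

This relation is transitive, and isolated vertices can always be added. So $\mathbb H_2$ is a graph poset. Its generic graph satisfies $(\ast)$: once a condition $p$ in the generic filter contains $\alpha$ and $\beta$, all exceptions for that pair belong to $V_p$.

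For $k<\omega$, $s\in2^k$ and $\lambda<\omega_1$, define a pattern $\tau_{s,\lambda}$ by
$$\begin{aligned}\ell^-(x)&=x&&\text{for }x\ge\lambda\text{ with }s^\frown0\subseteq e_x,\\ \ell^+(z)&=w_k(\lambda,z)&&\text{for }z\ge\lambda\text{ with }s^\frown1\subseteq e_z.\end{aligned}$$
Let $\mathcal L_2$ be the set of these patterns.

For $k\ge1$, the $\ell^+$-spread sets are nonstationary, although every $\ell^+$-unbounded set contains an uncountable one. In this respect they behave like the antichains of Krueger's tree.

**Lemma 5.3.** $\mathbb H_2$ is $\mathcal L_2$-reflecting.

*Proof.* Consider an amalgam $r$. All vertices of $V_r\setminus V_{p'}$ lie above $V_{p'}$, so $r\le p'$.

To see that $r\le p$, suppose $a\in L$ is adjacent to $\alpha,\beta\in V_p$, where $a<\alpha<\beta$. Then $\alpha,\beta\in U$. Since the sets $X'_j$ are disjoint, there is a single $i$ with $a\in X'_i$ and $\alpha,\beta\in Z_i$.

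Let the $i$th pattern be $\tau_{s,\lambda}$, and put $k=|s|$. The real $e_a$ extends $s^\frown0$, while $e_\alpha$ and $e_\beta$ extend $s^\frown1$. Thus $\Delta(a,\beta)=k<\Delta(\alpha,\beta)$. Since $Z_i$ is spread,
$$\lambda\le a<\alpha<w_k(\lambda,\beta).$$
By (3), $w_k(a,\beta)=w_k(\lambda,\beta)>\alpha$. So the triple is good. ∎

**Lemma 5.4.** A graph realizing every pattern in $\mathcal L_2$ has no uncountable independent set.

*Proof.* Let $Y\subseteq\omega_1$ be uncountable. The set $\{e_y:y\in Y\}$ has two distinct condensation points. So for some finite $s$, both sets $Y_t=\{y\in Y:s^\frown t\subseteq e_y\}$, for $t<2$, are uncountable. Apply Lemma 5.1 to $Y_1$ and $k=|s|$ to obtain $\lambda$. Then $\tau_{s,\lambda}$ gives an edge between $Y_0\setminus\lambda$ and $Y_1\setminus\lambda$. ∎

## 6. Proofs of Theorem A and Corollary B

Apply Theorem 2.2 to $(\mathbb H_1,\mathcal L_1)$, using Lemma 4.1. Counting nice names shows that $2^{\aleph_1}=\aleph_2$ still holds. In that extension apply Theorem 2.2 to $(\mathbb H_2,\mathcal L_2)$, using Lemma 5.3. The two-step iteration is ccc and has a dense subset of size $\aleph_2$. Let $G_1$ and $G_2$ be the two generic graphs.

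Any ccc extension of the resulting model is also a ccc extension of the intermediate model. In any such extension, therefore, $G_1$ realizes all patterns in $\mathcal L_1$ and $G_2$ realizes all patterns in $\mathcal L_2$. Triangle-freeness of $G_1$ and property $(\ast)$ of $G_2$ are absolute. Now apply Lemmas 4.2, 5.2 and 5.4 in that extension, identifying $(\omega_1,<_c)$ with $\omega_1^2$. This proves Theorem A.

If the ground model satisfies GCH, the extension in Theorem A satisfies $\kappa^{<\kappa}=\kappa$ for every regular $\kappa\ge\aleph_2$. By the Solovay–Tennenbaum theorem [13], for every such $\kappa$ there is a ccc poset forcing $\mathrm{MA}+2^{\aleph_0}=\kappa$. Both graphs keep their properties in this further extension. This proves Corollary B. ∎

## 7. Sharpness

The following result is not new. We include a proof so that the optimality of $\omega^2+1$ can be checked here.

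**Proposition 7.1.** $\mathrm{MA}_{\aleph_1}$ implies $\omega_1\to(\omega_1,\omega^2)^2$.

*Proof.* Let $G$ be a graph on $\omega_1$ with no uncountable independent set. It suffices to show that every uncountable $X$ contains a clique of type $\omega$ with uncountably many common neighbors in $X$. Repeating this $\omega$ times, each time among the common neighbors above the cliques already chosen, gives a clique of type $\omega^2$.

Under $\mathrm{MA}_{\aleph_1}$ every ccc poset is Knaster. The singletons show that the poset of finite independent subsets of $X$ is not Knaster, so it is not ccc. The $\Delta$-system lemma gives $n<\omega$ and sets $E_\xi=\{E_\xi(i):i<n\}\subseteq X$, for $\xi<\omega_1$, such that whenever $\xi<\eta$ we have $E_\xi<E_\eta$ and an edge joins $E_\xi$ to $E_\eta$.

Take a model $N$ containing $G$ and this sequence, and put $\delta=\delta_N$. Let $\mathcal Y$ be the countable family of uncountable subsets of $\omega_1$ that belong to $N$. Let $\mathcal F$ be maximal among the filters on $\delta$ all of whose members meet every member of $\mathcal Y$.

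*Claim.* For $K\subseteq\delta$ and $Y\in\mathcal Y$, there are $Y'\subseteq Y$ in $\mathcal Y$ and $D\in\mathcal F$ such that $Y'\cap D$ is contained in $K$ or is disjoint from $K$.

Put $K^*=K\cup(\delta\setminus Y)$. If $K^*\in\mathcal F$, take $Y'=Y$ and $D=K^*$. Otherwise maximality gives $D\in\mathcal F$ and $Y''\in\mathcal Y$ with $Y''\cap D\cap K^*=\emptyset$. Then $D$ misses $Y''\setminus Y$, so that set is countable. Take $Y'=Y''\cap Y$. This proves the claim.

For each $\eta\ge\delta$, the finitely many sets
$$K^\eta_{ij}=\{\xi<\delta:E_\xi(i)\text{ is adjacent to }E_\eta(j)\}$$
cover $\delta$. Apply the claim to them successively, shrinking $Y$ each time. The disjoint alternative cannot occur every time. We obtain $Y\in\mathcal Y$, $i,j<n$ and $D_\eta\in\mathcal F$ with $Y\cap D_\eta\subseteq K^\eta_{ij}$. The same $Y,i,j$ work for all $\eta$ in some uncountable set $B$.

Write $v_\xi=E_\xi(i)$. Call a finite set $s\subseteq Y$ *extendible* if $\{v_\xi:\xi\in s\}$ is a clique and the set
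$$Y_s=\{\zeta\in Y:\text{ for all }\xi\in s,\ \xi<\zeta\text{ and }v_\xi\text{ is adjacent to }v_\zeta\}$$
is uncountable. If $s$ is extendible, then so is $s\cup\{\zeta\}$ for all but countably many $\zeta\in Y_s$. Otherwise we could recursively choose an uncountable independent set from the exceptional vertices $v_\zeta$. When $s\subseteq\delta$, the set of $\zeta\in Y_s$ with $s\cup\{\zeta\}$ extendible belongs to $\mathcal Y$, so it meets every member of $\mathcal F$.

Consider the pairs $(s,b)$ with $s\subseteq Y\cap\delta$ extendible and $b\subseteq B$ finite. Put $(s',b')\le(s,b)$ if $s'$ end-extends $s$, $b'\supseteq b$, and $s'\setminus s\subseteq D_\eta$ for every $\eta\in b$. This poset is $\sigma$-centered. The requirements $|s|\ge k$, for $k<\omega$, and $\eta\in b$, for $\eta\in B$, are dense.

By $\mathrm{MA}_{\aleph_1}$ there is $S\subseteq Y\cap\delta$ of type $\omega$ such that $\{v_\xi:\xi\in S\}$ is a clique and $S\setminus D_\eta$ is finite for every $\eta\in B$. After removing finitely many points from $S$, we have $S\subseteq D_\eta$ for uncountably many $\eta\in B$. The corresponding vertices $E_\eta(j)$ are common neighbors of the clique. ∎
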